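# The optimal exponent in the Aizenbud–Avni bound on representation growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** A semisimple compact $p$-adic group has at most $n^{1+o(1)}$ irreducible representations of dimension at most $n$. The exponent $1$ is attained exactly when there is a factor of type $A_1$; otherwise the exponent is at most $9/10$. The best previous general bound was that the exponent is less than $2$. For arithmetic groups with the congruence subgroup property, of type other than $A_1$, we lower the known exponent $2$ to the optimal value $1$.

## 1. Introduction

Let $R_n(\Gamma)$ be the number of irreducible complex representations of $\Gamma$ of dimension at most $n$, taken continuous if $\Gamma$ is profinite. The number
$$\alpha(\Gamma)=\limsup_{n\to\infty}\frac{\log R_n(\Gamma)}{\log n}$$
is the abscissa of convergence of $\zeta_\Gamma(s)=\sum_{\chi\in\operatorname{Irr}\Gamma}\chi(1)^{-s}$.

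### Previous results

Let $\Gamma$ be a compact open subgroup of a semisimple group over a $p$-adic field. Aizenbud and Avni [AA1] proved the first uniform bound, $\alpha(\Gamma)\le745$. It was lowered by Kapon [Ka] and by Glazer and Hendel [GH]. Budur [Bu] obtained $\alpha(\Gamma)<2$ for $\mathrm{SL}_N$.

The best general bounds I know are due to Herbig, Schwarz and Seaton [HSS]. They prove $\alpha(\Gamma)<2$ for all such $\Gamma$. Using [AA2], they deduce $\alpha(G(\mathbb Z))\le2$ for simply connected $\mathbb Q$-simple $G$ of $\mathbb Q$-rank at least $2$. These results come from rational singularities of representation varieties in genus $g$, which give $\alpha<2g-2$, so that approach ends at $2$.

Exact local values are known in a few cases. They include $1$ for $\mathrm{SL}_2$ [Ja] and $2/3$ for $\mathrm{SL}_3$ [AKOV1]; see also [Z2] for $\mathrm{SL}_4$ and [LL] for anisotropic groups. For arithmetic groups with the congruence subgroup property, the value is $2$ in type $A_1$ [LL] and $1$ in type $A_2$ [AKOV1].

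### New results

A simple Lie algebra over $\mathbb Q_p$ is absolutely simple over its centroid. Its *type* and *rank* will mean those of the corresponding absolute root system. For $r\ge2$ put
$$\beta_r=\min\Big\{\frac9{10},\ \frac45\cdot\frac{r+2}{r+1}\Big\}.$$

**Theorem A.** *Let $p$ be any prime, and let $\Gamma$ be a compact $p$-adic analytic group with nonzero semisimple Lie algebra. Let $b$ be the number of simple ideals of type $A_1$.*

1. *If $b\ge1$, then $R_n(\Gamma)\asymp n(\log n)^{b-1}$.*
2. *If $b=0$, then $\alpha(\Gamma)\le\beta_r\le 9/10$, where $r$ is the least rank of a simple ideal.*

*In particular $\alpha(\Gamma)\le1$, with equality if and only if $b\geq1$.*

**Theorem B.** *Let $G$ be a simply connected, absolutely almost simple group over a number field, not of type $A_1$ or $A_2$. Let $\Gamma$ be its group of $S$-integral points, and assume that the congruence kernel is finite. Then $\alpha(\Gamma)\le49/50$.*

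So the optimal uniform bound outside type $A_1$ is $1$, and only type $A_2$ attains it. For example, $\alpha(\mathrm{SL}_N(\mathbb Z))\le49/50<\alpha(\mathrm{SL}_3(\mathbb Z))$ for all $N\ge4$.

**Theorem C.** *Let $G$ be a connected complex semisimple group with no factor of type $A_1$. For $n\ge3$, the map $G^n\to G$ given by $z_1^2\cdots z_n^2$ is flat, and its fibres are reduced with rational singularities.*

Together with the orientable case [HSS], this shows that for such $G$ the scheme $\operatorname{Hom}(\pi_1\Sigma,G)$ has rational singularities for every closed surface $\Sigma$ of negative Euler characteristic. The bound $\alpha<2$ does not reach Euler characteristic $-1$.

I do not claim that $\beta_r$ or $49/50$ is optimal, and fields of positive characteristic are not treated.

### Method

We count functionals on a Lie lattice one $p$-adic digit at a time, following the reductions of their stabilizers. These are the *shadows* of [AKOV3]. Zordan [Z1, Z2] used shadows and their derived algebras to count lifts under additional lifting or smoothness hypotheses.

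There are three new ingredients: a uniform bound on the abelianization of a shadow (§2), a count that needs no such hypotheses (§3), and an analogous bound for finite groups (§5).

## 2. An inequality for Lie subalgebras

In this section the ground field is algebraically closed of characteristic $0$. Write $a(\mathfrak h)=\dim\mathfrak h/[\mathfrak h,\mathfrak h]$, and let $\kappa$ be the Killing form. On the projective variety of subalgebras of a given dimension, the condition $a(\mathfrak h)\ge a_0$ is closed.

**Lemma 2.1.** *Let $\mathfrak m$ be semisimple of rank $r_0$, with $n_0$ positive roots. Let $\mathfrak u$ be a subalgebra of the nilradical of a Borel subalgebra $\mathfrak b$. Then*

(a) $2a(\mathfrak u)\le n_0+r_0$;

(b) $a(\mathfrak u)\le\dim\mathfrak m-2\dim\mathfrak u$.

*Proof.* (a) By Borel's fixed point theorem for the maximal torus, we may assume that $\mathfrak u$ is a sum of positive root spaces. Let $A$ be the set of its roots that do not occur in $[\mathfrak u,\mathfrak u]$. No element of $A$ is a sum of two elements of $A$, so no three elements of $A\cup-A$ sum to zero. Hence the form $\kappa([u,v],w)$ vanishes on $\bigoplus_{\gamma\in A\cup-A}\mathfrak m_\gamma$, which has dimension $2a(\mathfrak u)$.

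By the fixed point theorem again, the form vanishes on a $\mathfrak b$-stable subspace of the same dimension. If this subspace contained a negative root vector $e_{-\gamma}$, it would also contain $h_\gamma$ and $e_\gamma$. The form is nonzero on that triple. So the subspace lies in $\mathfrak b$, which has dimension $n_0+r_0$. (Null subspaces of this trilinear form were studied by Hivert [Hi].)

(b) Some nilpotent orbit $\mathcal O$ meets $\mathfrak u$ densely. Its intersection with the nilradical has dimension $\frac12\dim\mathcal O$ [CG, Theorem 3.3.7], so $\dim\mathcal O\ge2\dim\mathfrak u$. For $e\in\mathcal O\cap\mathfrak u$ we get
$$a(\mathfrak u)\le\dim\mathfrak u/[e,\mathfrak u]=\dim\ker(\operatorname{ad}e|_{\mathfrak u})\le\dim\mathfrak m-\dim\mathcal O.\qquad\square$$

Now let $\mathfrak g$ be simple of rank $r$, with root system $\Phi$. Write $\mathfrak g_x$ for the centralizer of $x$. The space $\mathfrak g/\mathfrak g_x$ carries the symplectic form $\kappa(x,[\cdot,\cdot])$.

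**Lemma 2.2.** (a) *Let $x\ne0$. If a semisimple derivation killing $x$, or a semisimple automorphism fixing $x$, acts trivially on $\mathfrak g/\mathfrak g_x$, then it is trivial.*

(b) *A subspace of codimension $k$ in the span of $\Phi$ misses at least $k(2r-k+1)/2$ positive roots.*

*Proof.* (a) Let $D$ be the derivation, or the automorphism minus the identity. Then $\mathfrak g=\ker D\oplus D\mathfrak g$, and both summands normalize the subalgebra generated by $D\mathfrak g$. This subalgebra is therefore an ideal. It lies in $\mathfrak g_x$, so it is zero.

(b) Choose simple roots so that the roots in the subspace form a standard parabolic subsystem. This subsystem omits at least $k$ nodes of the Dynkin diagram. The sum of the simple roots along any path is a root, and $k(k+1)/2+k(r-k)$ paths have an endpoint among $k$ given nodes. $\square$

**Proposition 2.3.** *Let $r\ge2$. If a subalgebra $\mathfrak h\subset\mathfrak g$ of even codimension $c$ centralizes a nonzero element $x$, then*
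$$2a(\mathfrak h)\le\min\{c-2,\ \beta_rc\}.$$

*Proof.* Apply Borel's fixed point theorem to the closure of the orbit of $(\mathfrak h,[x])$. We may then assume that $\mathfrak h$ is stable under a Borel subalgebra $\mathfrak t\oplus\mathfrak n$, and that $x$ is a root vector for the highest root $\tilde\gamma$. Write
$$\mathfrak h=\mathfrak t_0\oplus\bigoplus_{\gamma\in\Psi}\mathfrak g_\gamma,\qquad t_0=\dim\mathfrak t_0,\qquad a=a(\mathfrak h).$$

Let $\Phi_0$ be the set of roots vanishing on $\mathfrak t_0$. It contains $\tilde\gamma$. Let $\mathfrak m$ be the semisimple subalgebra with root system $\Phi_0$. It has $n_0$ positive roots and rank $r_0\le r-t_0$.

If $\gamma\in\Psi$ is negative, then its coroot lies in $\mathfrak t_0$, so $\gamma\notin\Phi_0$. Let $t_1$ be the dimension of the span of these coroots, and put $k=r-t_1$. The subalgebra $\mathfrak u=\bigoplus_{\gamma\in\Psi\cap\Phi_0}\mathfrak g_\gamma$ lies in $\mathfrak n\cap\mathfrak m$. Every root in $\Psi\setminus\Phi_0$ occurs in $[\mathfrak t_0,\mathfrak h]$. Hence
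$$a\le t_0-t_1+a(\mathfrak u).\tag{1}$$

By Lemma 2.2(a), the weights of $\mathfrak t_0$ on $\mathfrak g/\mathfrak g_x$ span $\mathfrak t_0^*$. They occur in opposite pairs because the space is symplectic. So the nonzero weight spaces of $\mathfrak g/\mathfrak h$ have total dimension at least $2t_0$. Adding the zero weight space gives
$$c\ge2t_0+r_0+2n_0-\dim\mathfrak u.\tag{2}$$

*First bound.* By (1), (2) and Lemma 2.1(a),
$$2a\le2t_0+n_0+r_0\le c-(n_0-\dim\mathfrak u).$$
This gives $2a<c$ unless $\dim\mathfrak u=n_0$.

In that remaining case $\mathfrak n\subset\mathfrak h$, since $[\mathfrak t_0,\mathfrak n]\subset\mathfrak h$. Whenever $\mathfrak n\subset\mathfrak h$ we have
$$a\le t_0+\sigma\le r,\tag{3}$$
where $\sigma\le r_0$ is the number of simple roots of $\Phi$ that lie in $\Phi_0$. Since $\tilde\gamma\in\Phi_0$ is not simple, $\sigma<n_0$. Thus $2a<2t_0+n_0+r_0\le c$ here too. As $c$ is even, $2a\le c-2$ in all cases.

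*Second bound.* Twice Lemma 2.1(a) plus Lemma 2.1(b) gives
$$5a(\mathfrak u)\le2(r_0+2n_0-\dim\mathfrak u)+r_0.$$
Combining this with (1), (2) and $t_0-t_1+r_0\le k$, we get
$$5a\le2c+k.\tag{4}$$
The negative roots in $\Psi$ span a subspace of codimension $k$, and $\mathfrak t_0\ne\mathfrak t$. Lemma 2.2(b) therefore gives
$$c\ge \tfrac12k(2r-k+1)+1+|\Phi^+\setminus\Psi|.\tag{5}$$
In particular $k\le2c/(r+1)$, and (4) yields $2a\le\frac45\cdot\frac{r+2}{r+1}\,c$.

It remains to show $2a\le\frac9{10}c$. This follows from the first bound if $c\le20$, and from (4) if $c\ge4k$. Otherwise $22\le c<4k$. Then (5) forces $k=r=6$, $c=22$ and $\mathfrak n\subset\mathfrak h$, so $a\le6$ by (3). $\square$

## 3. Proof of Theorem A

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $O$, uniformizer $\pi$ and residue field of order $q$. Let $\Lambda$ be a Lie $O$-lattice in an absolutely simple $F$-Lie algebra of dimension $d$ and rank $r$. Call $x\in\Lambda^*=\operatorname{Hom}_O(\Lambda,O)$ *primitive* if $x\notin\pi\Lambda^*$. Put $B_x(u,v)=x([u,v])$.

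### 3.1. Shadows

The alternating form $B_x$ is an orthogonal sum of a zero form and blocks $\pi^e\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $j\ge1$ write $\Lambda=U\oplus W$, where $U$ is the sum of the blocks with $e<j$ and $W$ is the sum of the rest.

Put $c_j(x)=\operatorname{rank}U$. This number is even, is nondecreasing in $j$, and depends only on $x\bmod\pi^j$.

By the Jacobi identity,
$$\operatorname{Rad}_j(x)=\{v\in\Lambda:B_x(v,\Lambda)\subset\pi^jO\}$$
is a Lie subring. Its index in $\Lambda$ is $q^{c_1+\dots+c_j}$. Its image $\mathfrak h_j(x)=W/\pi W$ in $\Lambda/\pi\Lambda$ is the $j$-th *shadow*, a subalgebra of codimension $c_j(x)$.

Let $y\in\Lambda^*$, and let $Y$ be the matrix of $B_y$. Write the matrix of $B_x$ as $A\oplus\pi^j\omega$ on $U\oplus W$, and set $P=\pi^jA^{-1}$. Then $P\equiv0\pmod\pi$. A change of basis congruent to the identity modulo $\pi$ turns $B_{x+\pi^jy}$ into
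$$A(1+PY_{UU})\ \oplus\ \pi^j\Sigma(y),$$
where $\Sigma$ is the normalized Schur complement
$$\Sigma(y)=\omega+Y_{WW}-Y_{WU}(1+PY_{UU})^{-1}PY_{UW}.\tag{6}$$
The first block has the same elementary divisors as $A$. This has two consequences.

* **(S1)** $c_{j+\ell}(x+\pi^jy)=c_j(x)$ if and only if $\Sigma(y)\equiv0\pmod{\pi^\ell}$.
* **(S2)** $\mathfrak h_{j+1}(x+\pi^jy)$ is the radical of the form $\omega+B_y\bmod\pi$ on $\mathfrak h_j(x)$.

### 3.2. Counting functionals

**Proposition 3.1.** *Let $r\ge2$ and $\beta=\beta_r$. The number of primitive $x\bmod\pi^m$ with a given sequence $(c_1,\dots,c_m)$ is at most*
$$C\,q^{(1+\beta/2)(c_1+\dots+c_m)},$$
*where $C$ depends only on $\Lambda$.*

*Proof.* For even $c$, put $\delta=\max\{0,\lceil d-(1+\beta/2)c\rceil\}$. Let $X_L$ be the set of pairs $(W,x)$ such that $W\subset\Lambda$ is a direct summand of corank $c$, $x$ is primitive, and
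$$[W,W]\subset W+\pi^L\Lambda,\qquad B_x(W,\Lambda)\subset\pi^LO.$$
These sets are compact and decrease with $L$.

For a pair in $\bigcap_LX_L$, Proposition 2.3 applies to $W\otimes\overline F$. So the linear map $y\mapsto B_y|_W$, whose rank is $\dim [W,W]\otimes F$, has rank at least $\delta$.

The condition that some $\delta\times\delta$ minor of this map has valuation at most $\mu$ is open and independent of bases. By compactness, for some $\mu$ it holds on all of $\bigcap_LX_L$. By compactness again, it holds on $X_L$ for some $L>\mu$. Fix $\mu$ and $L$ that work for every even $c$.

Split $(c_1,\dots,c_m)$ into its at most $d+1$ constant runs, and consider a run $c_u=\dots=c_v=c$. It suffices to show that a class modulo $\pi^{u-1}$ has $O(q^{(v-u+1)(1+\beta/2)c})$ lifts modulo $\pi^v$ with these invariants. This is trivial if the run has length at most $L$.

Otherwise put $j=u+L-1$ and $\ell=v-j$. There are at most $q^{dL}$ lifts modulo $\pi^j$. Fix a representative $x$ of one of them with $c_u(x)=c_j(x)=c$, and use the notation of §3.1.

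All blocks of $U$ have $e\le j-L$. Hence $P\equiv0\pmod{\pi^L}$ and
$$[W,W]\subset\operatorname{Rad}_j(x)\subset W+\pi^LU.$$
Since $j\ge L$, we have $(W,x)\in X_L$.

By (S1), we must count the solutions of $\Sigma(y)\equiv0$ modulo $\pi^\ell$. Choose a $\delta\times\delta$ minor of valuation at most $\mu$, and fix the $d-\delta$ coordinates of $y$ that it does not involve.

Suppose that two solutions with these fixed coordinates are at distance $\varepsilon>0$ in the maximum norm. The linear term $Y_{WW}$ in (6) changes by at least $q^{-\mu}\varepsilon$ between them. The last term is a power series with coefficients in $\pi^LO$, so it changes by at most $q^{-L}\varepsilon<q^{-\mu}\varepsilon$. Therefore $q^{-\mu}\varepsilon\le q^{-\ell}$.

So there are at most $q^{\mu d}q^{\ell(d-\delta)}$ solutions in total. Since $d-\delta\le(1+\beta/2)c$, this is the required bound. $\square$

### 3.3. Conclusion

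If $\Delta\le\Gamma$ is open of index $i$, induction and restriction give $R_n(\Gamma)\le iR_n(\Delta)$ and $R_n(\Delta)\le iR_{in}(\Gamma)$. So we may replace $\Gamma$ by a product of uniform groups $\exp\Lambda$, one for each simple ideal. Here $\Lambda$ is a lattice over the integers of the centroid $F$, multiplied by a large power of $p$.

For such lattices the orbit method holds at every prime [Ho, Ja, GS]. It says that the irreducible characters $\chi$ of $\exp\Lambda$ correspond bijectively to the coadjoint orbits $\Omega$ in the Pontryagin dual of $\Lambda$. Moreover, for $\xi\in\Omega$, the number $\chi(1)^2=|\Omega|$ is the index of the radical of $\xi([\cdot,\cdot])$.

Fix a character $\psi$ of $F$ that is trivial on $O$ but not on $\pi^{-1}O$. The nontrivial characters of $\Lambda$ are $\psi(\pi^{-m}x)$, with $m\ge1$ and $x$ primitive modulo $\pi^m$. Thus
$$\zeta_{\exp\Lambda}(s)=1+\sum_{m\ge1}\ \sum_{x}q^{-(1+s/2)(c_1(x)+\dots+c_m(x))}.$$
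Since $[\Lambda,\Lambda]$ is open, there is $e_0$ such that $c_j(x)\ge2$ for all primitive $x$ and all $j>e_0$.

Suppose $r\ge2$. There are at most $(m+1)^d$ possible sequences $(c_1,\dots,c_m)$. For $s>\beta_r$, Proposition 3.1 gives
$$\zeta_{\exp\Lambda}(s)\le1+C\sum_{m\ge1}(m+1)^dq^{-(s-\beta_r)(m-e_0)}<\infty.$$
Zeta functions multiply over direct products, so part 2 follows.

Suppose $r=1$. Then $d=3$, so $c_j=2$ for $j>e_0$. Each $m$ contributes $\asymp q^m$ characters, all of degree $\asymp q^m$. Hence $R_n(\exp\Lambda)\asymp n$.

Finally, use the identity
$$R_n(\Gamma_1\times\Gamma_2)=\sum_{\chi\in\operatorname{Irr}\Gamma_2}R_{n/\chi(1)}(\Gamma_1).$$
By partial summation, each further factor with $R_n\asymp n$ contributes one factor $\log n$. A factor with $\zeta(1)<\infty$ does not change the order of growth. This proves part 1. $\square$

## 4. Proof of Theorem C

We use the following criterion of Aizenbud and Avni [AA1, §3]. Let $\varphi:X\to Y$ be a map of smooth varieties over a finitely generated field $k$ of characteristic $0$, and let $z\in X(k)$. Suppose that every finite extension of $k$ embeds in a $p$-adic field $F$ with this property: some nonnegative smooth compactly supported measure on $X(F)$, not vanishing at $z$, has a pushforward with continuous density. Then near $z$ the map is flat, with reduced fibres that have rational singularities.

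Embed $G$ in $\mathrm{GL}_N$, and let $z\in G(\mathbb C)^n$. Choose a finitely generated field $k$ over which $G$ and $z$ are defined. By Cassels' embedding theorem, any finite extension of $k$ embeds in some $\mathbb Q_p$ so that the entries of all $z_i^{\pm1}$ are integral. Then $z\in\Gamma^n$, where $\Gamma=G(\mathbb Q_p)\cap\mathrm{GL}_N(\mathbb Z_p)$.

On each finite quotient of $\Gamma$, the Frobenius–Schur formula says that $z_1^2\cdots z_n^2$ has density
$$\sum_\chi\nu(\chi)^n\chi(1)^{1-n}\chi,\qquad\nu(\chi)\in\{0,\pm1\}.$$
The corresponding series over $\operatorname{Irr}\Gamma$ is dominated by $\zeta_\Gamma(n-2)\le\zeta_\Gamma(1)$, which is finite by Theorem A. So it converges uniformly to a continuous density for the pushforward of Haar measure on $\Gamma^n$. The criterion applies. $\square$

## 5. A bound for finite stabilizers

For Theorem B we need estimates that are uniform in $p$, so we can no longer discard finite quotients.

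Fix an irreducible root system $\Phi$ of rank $r\ge2$. Let $\mathbf G\subset\mathrm{GL}(\mathfrak g)$ be the split adjoint group over $\mathbb F_p$, of dimension $d$. From now on $p$ is large in terms of $\Phi$, and implied constants depend only on $\Phi$ and on the real parameter $s$.

We use these standard facts.

* The algebra $\mathfrak g$ is absolutely simple with nondegenerate Killing form. Centralizers $\mathbf G_x$ are smooth, and nonzero orbits have dimension at least $2h^\vee-2\ge2r$.
* A subgroup of $\mathbf G$ cut out by affine-linear equations over $\mathbb F_p$ has $O(1)$ components, by Bézout's theorem. So it has $\asymp p^{\dim}$ rational points.
* For a fixed root system, the statements of §2 are first-order statements about an algebraically closed field. So they hold over $\overline{\mathbb F}_p$ for all root systems of rank at most $r$, once $p$ is large.

For a finite group $H$, let $\zeta_H^*(s)$ be the maximum of $\sum_\rho(\dim\rho)^{-s}$ over all complex $2$-cocycles. Here $\rho$ runs over the irreducible projective representations with the given cocycle.

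We have $\zeta_H^*(0)\le|\operatorname{Irr}H|$. If $N\trianglelefteq E$ and $\tau\in\operatorname{Irr}N$ is $E$-invariant, Clifford theory [Is, Chapter 11] gives
$$\sum_{\chi\in\operatorname{Irr}(E\mid\tau)}\chi(1)^{-s}\le\tau(1)^{-s}\zeta^*_{E/N}(s).\tag{7}$$

**Lemma 5.1.** *Let $\mathfrak l$ be an $\mathbb F_p$-Lie algebra of dimension at most $d$, and let $\omega$ be an alternating form on a subspace $\mathfrak h$. For $y\in\mathfrak l^*$, let $\mathfrak r_y$ be the radical of $\omega+B_y|_{\mathfrak h}$. The number of $y$ with $\operatorname{codim}_{\mathfrak l}[\mathfrak r_y,\mathfrak r_y]\le e$ is $O(p^e)$.*

*Proof.* It suffices to count those $y$ for which the form has a given rank $k$. Consider the scheme defined by its minors of size $k+1$. The tangent space at such a $y$ is
$$\{z:B_z|_{\mathfrak r_y}=0\}=[\mathfrak r_y,\mathfrak r_y]^\perp.$$
So $y$ lies on a geometric component of dimension at most $e$. The sum of the degrees of the components is $O(1)$ by Bézout's theorem. An affine variety of dimension $f$ and degree $D$ has at most $Dp^f$ points over $\mathbb F_p$. $\square$

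**Lemma 5.2.** *Let $I\le\mathbf G(\mathbb F_p)$ fix a nonzero $x\in\mathfrak g$. Let $S\le I$ be an abelian $p'$-subgroup with $|C_I(S)|_{p'}\ll|S|$. For every $p$-subgroup $Q\le\mathbf G(\mathbb F_p)$ centralizing $S$,*
$$|S|\cdot|\operatorname{Irr}Q|\ll(p^d/|I|)^{1/2}.$$

*Proof.* The group $\mathbf M=C_{\mathbf G}(S)^\circ$ is reductive, has Lie algebra $\mathfrak g^S$, and has bounded index in $C_{\mathbf G}(S)$. Let $n_0$ be its number of positive roots, $r_0$ its semisimple rank, and $z$ the dimension of its centre. Put $V=\mathfrak g/\mathfrak g_x$. We prove four estimates.

(i) $|\operatorname{Irr}Q|^2\ll p^{n_0+r_0}$.

The group $Q$ lies in a maximal unipotent subgroup of $\mathbf M$, and $\mathfrak q=\log Q$ is a subalgebra of the Lie algebra of that subgroup. The orbit method gives $|\operatorname{Irr}Q|=\sum_{y\in\mathfrak q^*}p^{-\operatorname{rank}B_y}$. If $B_y$ has rank $k$, Lemma 2.1(a) shows that $[\mathfrak r_y,\mathfrak r_y]$ has codimension at most $k+(n_0+r_0)/2$ in $\mathfrak q$. Now apply Lemma 5.1.

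(ii) $|C_I(S)|\ll p^{n_0+z}$.

The $p$-part of this order is at most $p^{n_0}$. The $p'$-part is $O(|S|)$, and $|S|\ll p^z$ because $S\cap\mathbf M$ is central in $\mathbf M$.

(iii) $[I:C_I(S)]\ll p^{\dim\mathfrak g_x-\dim\mathfrak g_x^S}$.

The left side is at most $[X:C_X(S)]$, where $X=\mathbf G_x(\mathbb F_p)$. Since $p\nmid|S|$, the centralizer of $S$ in the smooth group $\mathbf G_x$ is smooth, of dimension $\dim\mathfrak g_x^S$.

(iv) $|S|^2\ll p^{\dim V-\dim V^S}$.

By Lemma 2.2(a), $S$ acts faithfully on the symplectic space $(V^S)^\perp$. Its span there is a product of finite fields, of total degree at most $\dim(V^S)^\perp$, and is stable under the adjoint involution. The group $S$ lies in the subgroup $\{g:gg^*=1\}$. A field factor of degree $2f$ with nontrivial involution contributes $p^f+1$ elements to this subgroup. An interchanged pair of fields of degree $f$ contributes $p^f-1$, and a field with trivial involution contributes $2$. This proves (iv).

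Multiply the four estimates. Since $2n_0+r_0+z=\dim\mathfrak g^S=\dim\mathfrak g_x^S+\dim V^S$, we obtain $|S|^2|\operatorname{Irr}Q|^2|I|\ll p^d$. $\square$

Fix $H\le\mathbf G(\mathbb F_p)$. For an abelian $p'$-subgroup $S\le H$, let $\mathbb F_p[S]$ be its linear span in $\operatorname{End}\mathfrak g$, and put $\widehat S=H\cap\mathbb F_p[S]$. This is an abelian $p'$-group with the same span as $S$, and hence the same centralizer. Call $I\le H$ *saturated* if $S\le I$ always implies $\widehat S\le I$.

**Lemma 5.3.** *Let $s>1$. There is a family $\mathcal S$ of abelian $p'$-subgroups of $H$, forming $O((\log p)^d)$ conjugacy classes, such that every saturated $I\le H$ contains some $S\in\mathcal S$ with*
$$|C_I(S)|_{p'}\ll|S|\qquad\text{and}\qquad\zeta^*_{I/O_p(I)}(s)\ll|S|.$$

*Proof.* Start from the trivial group. A *step* replaces $S$ by $\widehat{\langle S,g^{d!}\rangle}$, where $g\in C_H(S)$ has order a power of a prime $\ell\ne p$ and $g^{d!}\notin S$. Let $\mathcal S$ consist of all groups obtained by such steps. Each step increases $\dim\mathbb F_p[S]$, which is at most $d$. So there are at most $d$ steps.

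At each step there are $O(\log p)$ choices of $\ell$. Up to conjugacy in $C_H(S)$, the element $g$ lies in a fixed Sylow $\ell$-subgroup. That subgroup is monomial in some basis over $\overline{\mathbb F}_p$, and $g^{d!}$ is diagonal in this basis. The algebra $\mathbb F_p[g^{d!}]$ is determined by which diagonal entries coincide, so it has $O(1)$ possibilities. This bounds the number of conjugacy classes in $\mathcal S$.

Given a saturated $I$, perform steps with $g\in I$ for as long as possible, and let $S\le I$ be the result. Any Sylow $\ell$-subgroup of $C_I(S)$, for $\ell\ne p$, has a diagonalizable subgroup of index dividing $d!$. That subgroup has at most $d$ generators, and its $d!$-th powers lie in $S$. So $|C_I(S)|_{p'}$ divides $(d!)^{d+1}|S|$.

The group $\bar I=I/O_p(I)$ acts faithfully on the semisimplification of $\mathfrak g$ and has no nontrivial normal $p$-subgroup. By Larsen and Pink [LP, Theorem 0.2], it has normal subgroups $A\le J$ with the following properties: $[\bar I:J]=O(1)$, $A$ is an abelian $p'$-group, and $J/A$ is a direct product of simple groups of Lie type in characteristic $p$. There are at most $d^2$ factors, since each has order divisible by $p$.

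The group $\bar I/C_{\bar I}(A)$ faithfully permutes the at most $d$ eigencharacters of $A$. So all $d!$-th powers centralize $A$. So does $J$, because it is generated by $A$ and by $p$-elements.

Let $S'\le S$ be generated by the $d!$-th powers used in the steps. It has the same span as $S$. By coprime action, $C_I(S)=C_I(S')$ maps onto $C_{\bar I}(S')$, which contains $A$. Hence $|A|\ll|S|$.

It remains to show $\zeta^*_{\bar I}(s)\ll|A|$. Passing from $\bar I$ to $J$ costs a bounded factor. In a finite central extension $\tilde J$ we have $\tilde J=\tilde A[\tilde J,\tilde J]$. By the three subgroups lemma, $[\tilde J,\tilde J]$ centralizes $\tilde A$. Thus the at most $|A|$ irreducible characters of $\tilde A$ with a given central character are all $\tilde J$-invariant. By (7),
$$\zeta_J^*(s)\le|A|\,\zeta^*_{J/A}(s).$$

The last factor is at most the zeta function of the universal central extension of $J/A$, which is a product of at most $d^2$ quasisimple groups. For $s>1$, Liebeck and Shalev [LS, Theorem 1.1] prove that $\zeta_E(s)\to1$ as $|E|\to\infty$ over finite quasisimple groups $E$. So this factor is bounded. $\square$

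**Proposition 5.4.** *Let $H\le\mathbf G(\mathbb F_p)$ fix a nonzero element of $\mathfrak g$, and put $D=p^d/|H|$. Then*
$$\zeta_H^*(s)\ll(\log p)^dD^{1/2}\quad(s>1),\qquad\zeta_H^*(s)\ll(\log p)^dD^{0.52}\quad(s>0.98).$$

*Proof.* Realize a cocycle by a finite central extension $\tilde H$ with kernel $Z$, together with a character $\lambda$ of $Z$. Tildes denote preimages in $\tilde H$. Note that $H$ acts on $\tilde H$ by conjugation. Assume first that $s>1$.

*Step 1: chains.* We iterate Clifford theory, as in [Av] and in Navarro's construction of the nucleus of a character [Na]. A *chain* is built as follows. Start with $I_0=H$. Given $I_i$, put $N_i=O_p(\tilde I_i)$ and choose $\tau_i\in\operatorname{Irr}N_i$ lying over $\tau_{i-1}$, where $\tau_{-1}=\lambda|_{O_p(Z)}$. Let $I_{i+1}$ be the stabilizer of $\tau_i$ in $I_i$.

The groups $I_i$ decrease and the groups $N_i$ increase, so the chain stabilizes at a triple $(I,N,\tau)$. Since $N$ fixes $\tau_i$, the restriction $\tau|_{N_i}$ is a multiple of $\tau_i$.

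By the Clifford correspondence, every character in $\operatorname{Irr}(\tilde H\mid\lambda)$ is induced, for some chain, from a character of $\tilde I$ lying over the invariant character $\tau\lambda$ of $NZ$. Conjugate chains give the same characters. Since $\tilde I/NZ=I/O_p(I)$, inequality (7) shows that each conjugacy class of chains contributes at most
$$[H:I]^{-s}\,\zeta^*_{I/O_p(I)}(s).\tag{8}$$

We next use the Glauberman correspondence [Is, Theorems 13.1 and 13.29]. If an abelian $p'$-group $S$ acts on a $p$-group $N$, there is a canonical bijection $\tau\mapsto\tau^*$ from the $S$-invariant irreducible characters of $N$ to $\operatorname{Irr}C_N(S)$. For an invariant irreducible character $\tau'$ of an $S$-stable normal subgroup, $\tau$ lies over $\tau'$ if and only if $\tau^*$ lies over $\tau'^*$.

*Step 2: $I$ is saturated.* Let $S\le I$ be an abelian $p'$-subgroup, and suppose inductively that $\widehat S\le I_i$. By coprimality, $C_{N_i}(S)$ consists of the elements of $N_i$ whose image in $H$ centralizes $S$. The same holds for $\widehat S$, so $C_{N_i}(S)=C_{N_i}(\widehat S)$.

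The two groups therefore fix equally many irreducible characters of $N_i$. As $S\le\widehat S$, they fix the same ones. So $\widehat S$ fixes $\tau_i$ and lies in $I_{i+1}$.

*Step 3: counting chains.* Fix an abelian $p'$-subgroup $S\le H$ and a Sylow $p$-subgroup $Q$ of $C_H(S)$. We claim that the chains with $S\le I$ lie in at most $|\operatorname{Irr}Q|$ conjugacy classes.

Let $Q_1$ be the Sylow $p$-subgroup of $\tilde Q$. After conjugating a chain by $C_H(S)$, we may assume $C_N(S)\le Q_1$. Choose $\eta\in\operatorname{Irr}Q_1$ over $\tau^*$. It lies over $\lambda|_{O_p(Z)}$, so there are at most $|\operatorname{Irr}Q|$ possibilities for $\eta$.

Suppose that a second chain, denoted by primes, gives the same $\eta$. By Mackey's formula, after conjugating it by $Q_1$, the characters $\tau^*$ and $\tau'^*$ share a constituent on $C_N(S)\cap C_{N'}(S)$.

If $I_i=I_i'$, then $N_i=N_i'$. On $C_{N_i}(S)$ the two characters restrict to multiples of $\tau_i^*$ and $\tau_i'^*$ respectively. Hence $\tau_i=\tau_i'$ and $I_{i+1}=I_{i+1}'$. By induction the chains coincide, which proves the claim.

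*Step 4: summation.* To each conjugacy class of chains attach a group $S\in\mathcal S$ by Lemma 5.3. By Lemma 5.2, the contribution (8) is
$$\ll\frac{|S|}{[H:I]}\ll\frac{(p^d/|I|)^{1/2}}{[H:I]\,|\operatorname{Irr}Q|}\le\frac{D^{1/2}}{|\operatorname{Irr}Q|}.$$
Sum this using Step 3 and the number of conjugacy classes in $\mathcal S$. The first bound follows.

For the second bound, recall that $\mathbf G(\mathbb F_p)$ has $O(p^r)$ conjugacy classes, and that $D\gg p^{2r}$. Therefore
$$\zeta_H^*(0)\le|\operatorname{Irr}H|\le[\mathbf G(\mathbb F_p):H]\,|\operatorname{Irr}\mathbf G(\mathbb F_p)|\ll Dp^r\ll D^{3/2}.$$
Hölder's inequality gives $\zeta_H^*(s)\le\zeta_H^*(s/0.98)^{0.98}\,\zeta_H^*(0)^{0.02}$. The resulting exponent of $D$ is $0.49+0.03=0.52$. $\square$

## 6. Proof of Theorem B

By [AKOV2, Theorem 1.1], $\alpha(\Gamma)$ depends only on the absolute root system $\Phi$ when the congruence kernel is finite. So let $G$ be the simply connected Chevalley group of type $\Phi$. The group $G(\mathbb Z)$ has the congruence subgroup property [Ma]. By [AKOV2, Theorem 1.4], its abscissa is that of $\prod_p\zeta_{G(\mathbb Z_p)}(s)$.

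Fix $s=0.98+\varepsilon$ with $0<\varepsilon<0.02$. Every factor is finite by Theorem A. It suffices to prove that, for large $p$,
$$\zeta_{G(\mathbb Z_p)}(s)-1\ll(\log p)^dp^{-1-\varepsilon}.\tag{9}$$

Put $K=G(\mathbb Z_p)$. Let $\Lambda$ be its Lie lattice, identified with $\Lambda^*$ by the Killing form, and let $\mathfrak g=\Lambda/p\Lambda$. The orbit method applies $K$-equivariantly to the congruence subgroup $K_1=\exp(p\Lambda)$ [Ja, GS].

A primitive $x\bmod p^m$ defines the character $pv\mapsto\psi(p^{-m}x(v))$ of $p\Lambda$. This gives a character $\theta_x\in\operatorname{Irr}K_1$ with
$$\theta_x(1)^2=|K_1\cdot x|=p^{c_1(x)+\dots+c_{m-1}(x)}.$$
Let $Z_m$ be the part of $\zeta_K(s)$ that comes from characters over these $\theta_x$, and put $Z_0=\zeta_{G(\mathbb F_p)}(s)-1$. The left side of (9) is $\sum_{m\ge0}Z_m$.

### Stabilizers

The stabilizer of $\theta_x$ is $K_1\operatorname{Stab}_K(x\bmod p^m)$. Let $H_x$ be its image in $\mathbf G(\mathbb F_p)$. This group fixes $x\bmod p\ne0$. We claim that
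$$D_x:=p^d/|H_x|\gg p^{c_m(x)}.\tag{10}$$

Let $\mathcal A\subset\operatorname{End}\mathfrak g$ be the algebra spanned by $H_x$. The elements of $\mathbf G$ that lie in $\mathcal A\otimes\overline{\mathbb F}_p$ form an algebraic subgroup, which is cut out by linear equations and contains $H_x$. So it suffices to show that $\operatorname{ad}\bar v\in\mathcal A$ implies $\bar v\in\mathfrak h_m(x)$.

Such an element $\operatorname{ad}\bar v$ lifts to an endomorphism $T$ of $\Lambda$ that commutes with $\operatorname{ad}x$ modulo $p^m$. The Killing form is unimodular, so the trace form gives a $\Lambda$-equivariant projection $\operatorname{End}\Lambda\to\operatorname{ad}\Lambda\cong\Lambda$. The image of $T$ lifts $\bar v$ and commutes with $x$ modulo $p^m$. This proves (10).

The kernel of $K\to\mathbf G(\mathbb F_p)$ is the product of $K_1$ and a central group of bounded order. The stabilizer of $\theta_x$ has index $\asymp D_x$ in $K$. By the Clifford correspondence and (7),
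$$Z_m\ll\sum_x\theta_x(1)^{-2-s}D_x^{-1-s}\zeta^*_{H_x}(s).$$
Proposition 5.4 and (10) now give
$$Z_m\ll(\log p)^d\sum_xp^{-1.49(c_1+\dots+c_{m-1})-(1.46+\varepsilon)c_m}.\tag{11}$$
Both sums run over primitive $x\bmod p^m$.

### The terms with $m\ge2$

Put $g(c)=\max\{1,c/20\}$. Every shadow centralizes $x\bmod p$. By Proposition 2.3, a shadow $\mathfrak h$ of codimension $c$ satisfies
$$\operatorname{codim}_{\mathfrak g}[\mathfrak h,\mathfrak h]\le\tfrac32c-g(c).$$

Fix $(c_1,\dots,c_m)$, put $c_0=0$, and choose $x$ one digit at a time, using (S2).

* If $c_{j+1}=c_j$, the admissible digits lie in one coset of $[\mathfrak h_j,\mathfrak h_j]^\perp$. So there are at most $p^{3c_{j+1}/2-g(c_{j+1})}$ of them.
* If $c_{j+1}>c_j$, Lemma 5.1 gives the same bound up to a constant factor. For $j=0$, take $\mathfrak h=\mathfrak g$ and $\omega=0$. This case occurs at most $d$ times.

So the number of $x$ with the given sequence is $O\big(\prod_jp^{3c_j/2-g(c_j)}\big)$, uniformly in $m$ and $p$.

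Insert this in (11). Each $j<m$ contributes the exponent $0.01c_j-g(c_j)\le-0.8$. The index $j=m$ contributes $0.04c_m-g(c_m)-\varepsilon c_m\le-0.2-\varepsilon$. Hence
$$\sum_{m\ge2}Z_m\ll(\log p)^d\sum_{m\ge2}(m+1)^dp^{-0.8(m-1)-0.2-\varepsilon}\ll(\log p)^dp^{-1-\varepsilon}.$$

### The terms with $m=0$ and $m=1$

For $1\le k\le r$, let $u_k$ be the least number of positive roots outside a subsystem of rank $r-k$. Put $u_0=r$. Since $\Phi\ne A_1,A_2$,
$$u_k\ge\max\{k+2,\,2k\}\qquad(0\le k\le r).$$
For $r\ge3$ this follows from Lemma 2.2(b). For $B_2$ and $G_2$, the triples $(u_0,u_1,u_2)$ are $(2,3,4)$ and $(2,5,6)$. Consequently
$$k-0.92u_k\le-0.84(u_k-k)\le-1.68.$$

Consider the nonzero $x\in\mathfrak g$ whose semisimple part has a centralizer of semisimple rank $r-k$. By the Jordan decomposition, they lie in $O(p^k)$ orbits. Each orbit has dimension $c\ge2u_k$ and $O(p^c)$ rational points. So (11) gives
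$$Z_1\ll(\log p)^d\sum_kp^{k-0.92u_k}\ll(\log p)^dp^{-1.68}.$$

For $Z_0$ we use Lusztig's Jordan decomposition of characters [Lu]. It partitions $\operatorname{Irr}G(\mathbb F_p)$ into series of bounded size, indexed by the semisimple classes of the dual group. Every degree in a series is divisible by the $p'$-part of the size of its class.

There are $O(p^k)$ classes whose centralizer has semisimple rank $r-k$. For $k\ge1$, the corresponding degrees are therefore $\gg p^{u_k}$. For $k=0$ we use the Landazuri–Seitz bound [LaS], by which every nontrivial character has degree $\gg p^r$. Thus
$$Z_0\ll\sum_kp^{k-su_k}\ll p^{-1.68}.$$
This proves (9), and with it Theorem B. $\square$

## References

[AA1] A. Aizenbud, N. Avni, *Representation growth and rational singularities of the moduli space of local systems*, Invent. Math. 204 (2016).

[AA2] A. Aizenbud, N. Avni, *Counting points of schemes over finite rings and counting representations of arithmetic lattices*, Duke Math. J. 167 (2018).

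[Av] N. Avni, *Arithmetic groups have rational representation growth*, Ann. of Math. 174 (2011).

[AKOV1] N. Avni, B. Klopsch, U. Onn, C. Voll, *Representation zeta functions of compact p-adic analytic groups and arithmetic groups*, Duke Math. J. 162 (2013).

[AKOV2] N. Avni, B. Klopsch, U. Onn, C. Voll, *Arithmetic groups, base change, and representation growth*, Geom. Funct. Anal. 26 (2016).

[AKOV3] N. Avni, B. Klopsch, U. Onn, C. Voll, *Similarity classes of integral p-adic matrices and representation zeta functions of groups of type $A_2$*, Proc. London Math. Soc. 112 (2016).

[Bu] N. Budur, *Rational singularities, quiver moment maps, and representations of surface groups*, IMRN (2021); arXiv:1809.05180.

[CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.

[GH] I. Glazer, Y. Hendel, *On singularity properties of word maps and applications to probabilistic Waring type problems*, Mem. Amer. Math. Soc. (2024).

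[GS] J. González-Sánchez, *Kirillov's orbit method for p-groups and pro-p groups*, Comm. Algebra 37 (2009).

[HSS] H.-C. Herbig, G. W. Schwarz, C. Seaton, *When does the zero fiber of the moment map have rational singularities?*, Geom. Topol. 28 (2024); arXiv:2108.07306.

[Hi] P. Hivert, *Equations of some wonderful compactifications*, arXiv:1003.1704.

[Ho] R. Howe, *Kirillov theory for compact p-adic groups*, Pacific J. Math. 73 (1977).

[Is] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.

[Ja] A. Jaikin-Zapirain, *Zeta function of representations of compact p-adic analytic groups*, J. Amer. Math. Soc. 19 (2006).

[Ka] G. Kapon, *Singularity properties of graph varieties*, preprint, 2019.

[LaS] V. Landazuri, G. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).

[LL] M. Larsen, A. Lubotzky, *Representation growth of linear groups*, J. Eur. Math. Soc. 10 (2008).

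[LP] M. Larsen, R. Pink, *Finite subgroups of algebraic groups*, J. Amer. Math. Soc. 24 (2011).

[LS] M. Liebeck, A. Shalev, *Fuchsian groups, finite simple groups and representation varieties*, Invent. Math. 159 (2005).

[Lu] G. Lusztig, *On the representations of reductive groups with disconnected centre*, Astérisque 168 (1988).

[Ma] H. Matsumoto, *Sur les sous-groupes arithmétiques des groupes semi-simples déployés*, Ann. Sci. École Norm. Sup. 2 (1969).

[Na] G. Navarro, *Vertices for characters of p-solvable groups*, Trans. Amer. Math. Soc. 354 (2002).

[Z1] M. Zordan, *Adjoint orbits of matrix groups over finite quotients of compact discrete valuation rings and representation zeta functions*, arXiv:1608.05725.

[Z2] M. Zordan, *Poincaré series of Lie lattices and representation zeta functions of arithmetic groups*, arXiv:1704.04165.
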